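\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\BC}{\mathbb C}\newcommand{\BR}{\mathbb R}
\newcommand{\CS}{\mathcal S}\newcommand{\CA}{\mathcal A}
\newcommand{\CP}{\mathcal P}\newcommand{\CQ}{\mathcal Q}\newcommand{\CZ}{\mathcal Z}
\newcommand{\g}{\mathfrak g}\renewcommand{\k}{\mathfrak k}\newcommand{\s}{\mathfrak s}
\newcommand{\sE}{\mathsf E}\newcommand{\sL}{\mathsf L}
\newcommand{\oH}{\operatorname{H}}\newcommand{\oU}{\operatorname{U}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Lie}{\operatorname{Lie}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\pro}{\operatorname{pro}}
\newcommand{\wot}{\mathbin{\widehat\otimes}}
\newcommand{\Gs}{\Gamma^\varsigma}\newcommand{\Smod}{\mathcal S\mathrm{mod}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prp}[thm]{Proposition}
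\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}\newtheorem*{remark}{Remark}

\begin{document}
\title[Schwartz homologies and Borel's conjecture]{Schwartz homologies and a local analogue of Borel's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real reductive group acting on a Nash manifold. We prove that the Schwartz homologies of the action, with coefficients in any Casselman--Wallach representation, are computed by the $K$-finite tempered distributions that are finite under the center of the enveloping algebra. Nothing is assumed about orbits or stabilizers, and the same holds for restrictions of Casselman--Wallach representations of larger groups. Consequently, the higher homologies are Hausdorff and of finite length as soon as the Hausdorff quotients in degree zero have finite length. In particular, they are finite dimensional for every real spherical subgroup. We also prove an unconditional extension theorem for such distributions, and show that Hausdorffness can fail for the Weil representation.
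\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Schwartz homologies}
We begin by recalling the homology theory of Chen and Sun \cite{CS}. Let $G$ be an almost linear Nash group with a maximal compact subgroup $K$. Gothic letters denote complexified Lie algebras. Write $\Smod_G$ for the category of smooth Fr\'echet representations of $G$ of moderate growth. For $W$ in this category, the Schwartz homologies $\oH^\CS_i(G;W)$ are the homologies of the complex of Fr\'echet spaces
\[
C_\bullet(G;W):=(\wedge^\bullet(\g/\k)\otimes W)_K
\]
(see \cite[Theorem 7.7]{CS}). A superscript $*$ indicates the continuous dual, and $\oH^i(G;W^*)$ denotes the cohomology of the dual complex. It is the dual of $\oH_i^\CS(G;W)$ whenever $\oH^\CS_{i-1}(G;W)$ is Hausdorff.

The basic problem raised in \cite{CS} is to decide when these spaces are Hausdorff. For Casselman--Wallach representations, Hausdorffness and finiteness have been established family by family. Suzuki and Tamori \cite{ST} treated symmetric subgroups. Wu and Zhang \cite{WZ} treated Bernstein--Zelevinsky derivatives and the pair $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$, and Geng and Xue \cite{GX} treated theta lifts. Xiao and Yu \cite{XY} treated Jacquet modules, proving Casselman's comparison conjecture. For spherical subgroups, degree zero was studied in \cite{AGKL}. Finiteness and Hausdorffness in higher degrees are recorded as unknown in \cite[Section 1.5]{Li}, even for reductive spherical subgroups.

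We will show, in one theorem, that the higher homologies are always determined by degree zero.

\subsection{Geometric representations}
Let $X$ be a $G$-Nash manifold and let $\sE$ be a tempered $G$-vector bundle over $X$, in the sense of \cite{CS}. Write $\Gs(X,\sE)$ for the space of Schwartz sections. For a closed $G$-stable semialgebraic subset $Z\subset X$, put
\[
\Gs_Z(X,\sE):=\Gs(X,\sE)/\Gs(X\setminus Z,\sE).
\]

\begin{dfn}
The bundle $\sE$ is \emph{tame} if it has finite rank and $X$ is covered by finitely many local charts, in each of which the matrix of $\eta\in\Lie(G_x)$ on the fibre $\sE_x$ is a semialgebraic function of $(x,\eta)$.

A representation $W$ in $\Smod_G$ is \emph{geometric} if there is an exact sequence
\[
0\to W\to W^0\to W^1\to\cdots
\]
in $\Smod_G$ such that every $W^j$ has the form $\Gs_Z(X,\sE)$ with $\sE$ tame.
\end{dfn}

\begin{exm}\label{exgeo}
Equivariant Nash vector bundles are tame. Thus the Schwartz space of every $G$-Nash manifold is geometric.

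Let $H$ be a Nash subgroup of $G$, and let $F$ be a finite dimensional representation in $\Smod_H$. Let $\Pi$ be a Casselman--Wallach representation of a reductive Nash group $G'$, on which $H$ acts through a Nash homomorphism $H\to G'$. Then the Schwartz produced representation $\pro_H^G(\Pi\otimes F)$ is geometric (Lemma \ref{geo}). For trivial $\Pi$ we get the Schwartz sections of homogeneous bundles. For $H=G$ we get the restrictions that occur in branching laws and theta correspondences.
\end{exm}

\subsection{A local analogue of Borel's conjecture}
In the rest of the Introduction, $G$ is reductive. Put $\CZ:=\oU(\g)^G$. For $W$ in $\Smod_G$, define the $(\g,K)$-module
\[
\CA(W):=\{\lambda\in W^*:\lambda\text{ is $K$-finite and $\CZ$-finite}\}.
\]
When $W$ is a Schwartz space, this is the local counterpart of the space of automorphic forms.

\begin{thm}\label{main}
Let $\pi$ be a Casselman--Wallach representation of $G$ with Harish-Chandra module $V$, and let $W$ be a geometric representation.
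\begin{enumerate}
\item[(a)] For all $i$ there is a natural isomorphism
\[
\oH^i(G;(\pi\wot W)^*)\cong\Ext^i_{\g,K}(V,\CA(W)).
\]
\item[(b)] There is a resolution $\widehat\pi_\bullet\to\pi$ by inverse limits of Casselman--Wallach representations, independent of $W$, such that the spaces $(\widehat\pi_j\wot W)_G$ are Hausdorff and
\[
\oH^\CS_i(G;\pi\wot W)\cong\oH_i\big((\widehat\pi_\bullet\wot W)_G\big)
\]
as topological vector spaces.
\end{enumerate}
\end{thm}

Thus Schwartz homologies are the derived functors of coinvariants already within the Casselman--Wallach category. For example, for an arbitrary Nash subgroup $H$, the space $\oH^i(H;(\pi\otimes F)^*)$ is an $\Ext$ group from $V$ to the $K$-finite $\CZ$-finite tempered sections of $G\times^HF^*$.

For finite dimensional $\pi$, assertion (a) is the statement of Borel's conjecture, proved by Franke \cite{Fr}, with the arithmetic quotient replaced by a Nash manifold. We neither use nor recover Franke's theorem.

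The key step concerns solvable groups. Call a Nash group \emph{triangular} if it has the form $S=A\ltimes N$, with $A\cong(\BR_{>0})^r$ and $N$ unipotent. Let $\CP(S)$ be the span of the functions
\[
na\mapsto p(\log n)\,q(\log a)\qquad(p,q\text{ polynomials}),
\]
on which $S$ acts by left translations.

\begin{thm}\label{solv}
For every geometric representation $W$ of a triangular group $S$,
\[
\oH^i(\s;\CP(S)\otimes W^*)=0\qquad\text{for all }i>0.
\]
\end{thm}

Theorems \ref{solv} and \ref{main} are proved in Sections \ref{secsolv} and \ref{secmain}. Filtering distributions by support and transversal order is the method of Casselman, Hecht and Mili\v{c}i\'c \cite{CHM}, who studied Bruhat cells. Enlarging the coefficients by unipotent representations is the idea behind the generalized semi-invariant distributions of \cite{GSS,HS}. What is new in Theorem \ref{solv} is that it allows arbitrary families of orbits. This is why it applies to the Iwasawa group $AN$ acting on any $G$-Nash manifold.

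\subsection{Finiteness and Hausdorffness}
Let $L$ be another reductive Nash group, and let $W$ be in $\Smod_{G\times L}$. Write $\Theta(\pi)$ for the maximal Hausdorff quotient of $(\pi\wot W)_G$. It is a representation in $\Smod_L$.

\begin{thm}\label{cw}
Assume that $W$ is geometric as a representation of $G$, and let $\pi$ be a Casselman--Wallach representation of $G$. Suppose that $\Theta(\pi')$ is a Casselman--Wallach representation of $L$ for every irreducible $\pi'$ whose $\CZ$-character occurs in $\pi$. Then, for all $i$, the space $\oH_i^\CS(G;\pi\wot W)$ is Hausdorff and is a Casselman--Wallach representation of $L$.
\end{thm}

For trivial $L$, this says that finite multiplicities imply homological finiteness. For $p$-adic groups, such an implication is due to Aizenbud and Sayag \cite{AS}. Inverse limits of Casselman--Wallach representations, which enter our proof, have been used in \cite{WZ,CWYZ}.

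Recall that a subgroup of $G$ is \emph{real spherical} if it has an open orbit on $G/P$, where $P$ is a minimal parabolic subgroup. The theorem of Kobayashi and Oshima \cite{KO} verifies the hypothesis of Theorem \ref{cw} in the following situation.

\begin{thm}\label{sph}
Let $H\rtimes L$ be a Nash subgroup of $G$, with $H$ Nash and $L$ reductive. Let $N_L$ be the unipotent radical of a minimal parabolic subgroup of $L$, and assume that $HN_L$ is real spherical. Then $\oH_i^\CS(H;\pi\otimes F)$ is a Casselman--Wallach representation of $L$, for all $i$, all Casselman--Wallach representations $\pi$ of $G$, and all finite dimensional $F$ in $\Smod_{H\rtimes L}$.

In particular, if $H$ is real spherical, then all the spaces $\oH_i^\CS(H;\pi\otimes F)$ are finite dimensional and Hausdorff.
\end{thm}

Here $H$ need not be reductive, its complexification need not be spherical, and its unipotent radical may act on $F$ by nontrivial unitary characters.

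\begin{exm}
Taking for $H$ the unipotent radical of a parabolic subgroup and $F=\BC$, we recover the Casselman--Wallach property of \cite{XY}. Suitable characters $F$ give the twisted Jacquet modules of \cite{WZ}.

If $W$ is the Weil representation of a dual pair $(G,L)$, the hypothesis of Theorem \ref{cw} is Howe's finite length theorem \cite{Ho}, and we recover \cite{GX}. Theorem \ref{cw} applies equally to any commuting pair of reductive groups acting on any Casselman--Wallach representation, such as a minimal representation of an exceptional group. In each case only degree zero has to be checked.
\end{exm}

Some hypothesis is necessary for Hausdorffness.

\begin{prp}\label{counter}
Let $\omega$ be the Weil representation of the metaplectic cover of $\mathrm{Sp}_{18}(\BR)$. There is an abelian unipotent Nash subgroup $U$ such that $\oH^\CS_0(U;\omega)$ is not Hausdorff.
\end{prp}

These three results are proved in Section \ref{secfin}. We do not decide whether twisted Jacquet modules of infinite length are always Hausdorff.

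\subsection{Automatic extensions}
The extension theorems of \cite{CS} require finitely many boundary orbits and a vanishing condition on each of them. For $\CZ$-finite distributions, no condition is needed.

\begin{thm}\label{ext}
Let $0\to W'\to W\to W''\to0$ be an exact sequence in $\Smod_G$ with $W''$ geometric. Then the restriction map $\CA(W)\to\CA(W')$ is surjective.
\end{thm}

Thus every $K$-finite $\CZ$-finite tempered distribution on a $G$-stable open Nash submanifold extends to a distribution of the same kind on the whole manifold. Likewise, for every Nash homomorphism $G\to G'$ of reductive groups, the functor $\Pi\mapsto\CA(\Pi|_G)$ is exact on Casselman--Wallach representations of $G'$.

\subsection{Structure of this article}
Section \ref{secpre} collects the facts that we quote and treats degree zero. Section \ref{secsolv} proves the vanishing theorem for triangular groups. In Section \ref{secmain} we construct the resolution $\widehat\pi_\bullet$ and prove Theorems \ref{main} and \ref{ext}. The last section contains the applications to finiteness and the counterexample.

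\section{Preliminaries on complexes and representations}\label{secpre}

\subsection{Complexes of Fr\'echet spaces}\label{secfre}
We use the following facts.
\begin{itemize}
\item A complex of Fr\'echet spaces is exact if and only if its dual is exact. This follows from the Hahn--Banach, open mapping and closed range theorems \cite{Tr}.
\item A quasi-isomorphism of such complexes induces topological isomorphisms of the homologies \cite[Lemma 1.14]{CS}. Its dual is a quasi-isomorphism, by the first fact applied to the cone.
\item The completed tensor product of an exact sequence of Fr\'echet spaces with a Fr\'echet space is exact, if either that space or all terms of the sequence are nuclear.
\end{itemize}

\subsection{Schwartz sections}
For closed $G$-stable semialgebraic subsets $Z'\subset Z\subset X$, there is an exact sequence
\begin{equation}\label{supp}
0\to\Gs_{Z\setminus Z'}(X\setminus Z',\sE)\to\Gs_Z(X,\sE)\to\Gs_{Z'}(X,\sE)\to0.
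\end{equation}
Suppose that $Z$ is a closed Nash submanifold, with complexified conormal bundle $\mathsf N^*$. By Borel's lemma \cite[Propositions 8.2 and 8.3]{CS}, the dual $\Gs_Z(X,\sE)^*$ has an exhaustive increasing filtration by subrepresentations, with graded pieces
\begin{equation}\label{borel}
\Gs(Z,\Sym^k\mathsf N^*\otimes\sE|_Z)^*,\qquad k\ge0.
\end{equation}
Tameness is preserved by tensor products and by restriction to stable Nash submanifolds or to Nash subgroups. So the bundles in \eqref{borel} are tame if $\sE$ is. Likewise, geometric representations remain geometric after restriction to a Nash subgroup, or after tensoring with a finite dimensional representation of moderate growth.

For a Nash subgroup $H$ of $G$ and $W_0$ in $\Smod_H$, the representation $\pro_H^GW_0$ is the space of $H$-coinvariants of the $W_0$-valued Schwartz densities on $G$. Up to Nash characters, it is $\Gs(G/H,G\times^HW_0)$, and the functor $\pro_H^G$ is exact \cite[Propositions 6.6, 6.7 and 7.1]{CS}. If $W_0$ or $W$ is nuclear, Shapiro's lemma gives a continuous homotopy equivalence
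\begin{equation}\label{shapiro}
C_\bullet(G;(\pro_H^GW_0)\wot W)\simeq C_\bullet(H;W_0\wot W),
\end{equation}
natural up to homotopy. Indeed, both sides are coinvariants of strong projective resolutions; see \cite[Proposition 7.4 and the proofs of Theorems 7.5 and 7.7]{CS}.

\subsection{Casselman--Wallach representations}
Let $G$ be reductive, with a minimal parabolic subgroup $P=MAN$, $M\subset K$. The following facts are in \cite{Wa}; see also \cite{BK}.
\begin{itemize}
\item A finitely generated or admissible $(\g,K)$-module on which $\CZ$ acts with a single generalized character has finite length.
\item The globalization $V\mapsto V^\infty$ is an exact equivalence from Harish-Chandra modules to Casselman--Wallach representations. These representations are nuclear, and their morphisms have closed images.
\item Every Casselman--Wallach representation embeds in, and is a quotient of, a representation $\pro_P^GE$ with $E$ finite dimensional.
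\end{itemize}

\begin{lem}\label{geo}
The representation $\pro_H^G(\Pi\otimes F)$ of Example \ref{exgeo} is geometric.
\end{lem}
\begin{proof}
Let $\sE$ be a tame $H$-bundle over $Y$. Then $G\times^H\sE$ is a tame $G$-bundle over $G\times^HY$. Indeed, in the chart given by a Nash local section $t$ of $G\to G/H$, an element $\eta$ of the stabilizer algebra at $(t(x),y)$ acts as $\Ad(t(x))^{-1}\eta$ acts on $\sE_y$.

Let $P'$ be a minimal parabolic subgroup of $G'$. Applying the observation to $P'\subset G'$ and then to $H\subset G$, we see that $\pro_H^G(\Pi\otimes F)$ is the space of Schwartz sections of a tame bundle when $\Pi=\pro_{P'}^{G'}E$. A general $\Pi$ has a right resolution by such representations, obtained by repeatedly embedding cokernels. The lemma follows from the exactness of $\pro_H^G$.
\end{proof}

The next lemma is a standard form of the Casselman--Wallach theorem.

\begin{lem}\label{zero}
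For every Harish-Chandra module $V$ and every $W$ in $\Smod_G$,
\[
\oH^0(G;(V^\infty\wot W)^*)=\Hom_{\g,K}(V,\CA(W)).
\]
\end{lem}
\begin{proof}
An invariant continuous bilinear form on $V^\infty\times W$ is determined by its restriction to $V\times W$. Conversely, let $\phi:V\to\CA(W)$ be a homomorphism, and let $W_0\subset W$ be the common kernel of $\phi(V)$.

For $v\in V$ and $w\in W$, the function $g\mapsto\phi(v)(g.w)$ is analytic, because $v$ is killed by an elliptic element of $\oU(\g)$. If $w\in W_0$, all its derivatives vanish on $K$, so it is zero. Hence $W_0$ is $G$-stable.

The $K$-finite vectors of $W/W_0$ embed in the contragredient $\widetilde V$. So $W/W_0$ is a Casselman--Wallach representation, and the embedding extends to a morphism $W/W_0\to\widetilde V^\infty$. Pairing with $V^\infty$ gives the required form.
\end{proof}

\section{A proof of Theorem \ref{solv}}\label{secsolv}

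\subsection{Polynomial functions on triangular groups}
Let $S=A\ltimes N$ be a nontrivial triangular group. If $N\ne1$, let $T_1$ be a one dimensional $A$-stable Nash subgroup of the center of $N$. Otherwise let $T_1$ be a coordinate subgroup of $A$. The group $\bar S:=S/T_1$ is again triangular. Repeating the choice and lifting, we get Nash subgroups $T_1,\dots,T_n$, each isomorphic to $\BR$ or $\BR_{>0}$, such that $S_j:=T_1\cdots T_j$ is a normal subgroup of dimension $j$, and $S_n=S$. Put $S_0:=1$.

Let $\xi$ span $\Lie(T_1)$, and define a Nash character $\alpha$ of $\bar S$ by $\Ad(s)\xi=\alpha(s)\xi$. In exponential coordinates, $\xi$ acts on $\CP(S)$ as a constant vector field. So it is surjective and locally nilpotent, and the submodules $\CP_k:=\ker\xi^k$ satisfy
\begin{equation}\label{poly}
\CP(S)=\bigcup_k\CP_k,\qquad\CP_1=\CP(\bar S),\qquad\CP_{k+1}/\CP_k\cong\CP(\bar S)\otimes\alpha^{-k}.
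\end{equation}
In particular, if $\xi$ is surjective (or bijective) on a module $D$, then it is so on every $\CP_k\otimes D$ and on $\CP(S)\otimes D$.

\subsection{The generic structure of an action}
For a Nash subgroup $Q$ of $S$, put $I(Q):=\{j:T_j\not\subset S_{j-1}Q\}$. For a subset $I\subset\{1,\dots,n\}$, put $\Omega_I:=\prod_{j\in I}T_j$, with the factors in increasing order.

\begin{lem}\label{coexp}
The product map $\Omega_{I(Q)}\to S/Q$ is a diffeomorphism. In particular, $Q$ is connected.
\end{lem}
\begin{proof}
We use induction on $n$. The Nash subgroup $T_1\cap Q$ is either $T_1$ or trivial. In the first case, pass to $\bar S$. In the second case $1\in I(Q)$, and $S/Q\to S/T_1Q$ is a principal $T_1$-bundle, as $T_1$ is normal. By induction, $\Omega_{I(Q)\setminus\{1\}}$ gives a global section of this bundle. Finally, $Q$ is connected because $S/Q$ is simply connected.
\end{proof}

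We use definable choice, stratification and dimension theory for semialgebraic sets; see \cite{BCR,vdD}.

\begin{lem}\label{generic}
Let $\sE$ be a tame bundle over an $S$-Nash manifold $X$ of pure dimension $d$. Outside an $S$-stable closed semialgebraic subset of dimension $<d$, the manifold $X$ is a finite disjoint union of connected $S$-stable open Nash submanifolds $X'$ with the following properties.
\begin{enumerate}
\item[(a)] Either $T_1$ acts trivially on $X'$, or the action gives a Nash isomorphism $T_1\times Y\to X'$ for some Nash submanifold $Y$.
\item[(b)] The bundle $\sE|_{X'}$ has a tempered frame whose associated complete flag is $S$-stable, with tame line bundles as successive quotients.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a semialgebraic set $\Sigma\subset X$ that meets every orbit exactly once. For $y\in\Sigma$, Lie's theorem gives a basis of $\sE_y$ whose flag is stable under the Lie algebra of the stabilizer $S_y$. The flag is then stable under the connected group $S_y$. By tameness, we may choose this basis semialgebraically in the charts of $\sE$.

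Partition $\Sigma$ into finitely many connected Nash submanifolds $C$, each contained in one chart, on which $I:=I(S_y)$ is constant and the basis is Nash. By Lemma \ref{coexp}, the action map
\begin{equation}\label{cell}
\Omega_I\times C\to X
\end{equation}
is injective with image $S.C$. It is an immersion at $(s,y)$ if and only if the tangent spaces at $y$ of $C$ and of $S.y$ meet trivially. This condition does not involve $s$. An injective Nash map is an immersion off a subset of smaller dimension, so the condition fails only on a subset of $C$ of smaller dimension. After refining the partition, all the maps \eqref{cell} are therefore immersions.

Those with $\dim\Omega_I+\dim C=d$ are open embeddings, and we take their images as the sets $X'$. The other images have dimension $<d$.

If $1\notin I$, the normal subgroup $T_1$ acts trivially on $X'$. If $1\in I$, take for $Y$ the image of $\Omega_{I\setminus\{1\}}\times C$. This proves (a).

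The action also gives an isomorphism of tempered bundles $\Omega_I\times\sE|_C\to\sE|_{X'}$, by which we transport the bases. The resulting flag is $S$-stable, since the flag at $y$ is $S_y$-stable. If $\Lie(S_y)$ acts by $\chi_y$ on one of the quotient lines, then the stabilizer algebra at $s.y$ acts on the corresponding line by $\chi_y\circ\Ad(s)^{-1}$. This is semialgebraic, which proves (b).
\end{proof}

\subsection{The vanishing}
Call an $\s$-module $D$ \emph{acyclic} if $\oH^i(\s;\CP(S)\otimes D)=0$ for all $i>0$. Extensions and increasing unions of acyclic modules are acyclic.

\begin{prp}\label{acyc}
If $\sE$ is tame, then $\Gs_Z(X,\sE)^*$ is acyclic.
\end{prp}
\begin{proof}
We use induction on $\dim S$ and, for a fixed $S$, induction on $d:=\dim Z$, with $X$ and $\sE$ arbitrary. There is nothing to prove if $S$ is trivial or $Z$ is empty. By \eqref{supp} and the second induction, we are free to delete from $X$ any closed $S$-stable semialgebraic subset of $Z$ of dimension $<d$.

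First delete the points near which $Z$ is not a Nash submanifold of dimension $d$. By \eqref{borel}, we are reduced to the case where $Z=X$ has pure dimension $d$. By Lemma \ref{generic}, we may further assume that $X$ is connected, that $\sE=\sL$ is a tame line bundle, and that one of the alternatives in (a) holds.

Put $D:=\Gs(X,\sL)^*$. We use the Hochschild--Serre spectral sequence for the ideal $\BC\xi$. It shows that, if $\xi$ is surjective on $\CP(S)\otimes D$, then
\begin{equation}\label{hs}
\oH^i(\s;\CP(S)\otimes D)=\oH^i\big(\bar\s;(\CP(S)\otimes D)^\xi\big),
\end{equation}
where the superscript $\xi$ denotes the kernel of $\xi$.

\emph{Case 1: $T_1$ acts trivially on $X$.} Then $\xi$ acts on $\sL$ by a function $\varphi$. It is smooth and semialgebraic, hence Nash.

Suppose that $\varphi=0$. Then $\sL$ is a tame $\bar S$-bundle. Moreover, $\xi$ is surjective on $\CP(S)\otimes D$, with kernel $\CP(\bar S)\otimes D$. By the first induction, \eqref{hs} vanishes for $i>0$.

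Suppose that $\varphi\neq0$. Its zero set has dimension $<d$, since $X$ is connected. It is $S$-stable, since $\varphi(s.x)=\alpha(s)^{-1}\varphi(x)$. Delete it. Now $1/\varphi$ is a Nash function, so $\xi$ is bijective on $D$, and hence on $\CP(S)\otimes D$. Thus \eqref{hs} vanishes for all $i$.

\emph{Case 2: $X=T_1\times Y$.} Identify $Y$ with $T_1\backslash X$, which makes it an $\bar S$-Nash manifold. The action trivializes $\sL$ along $T_1$, so that
\[
\Gs(X,\sL)=\CS(T_1)\wot\Gs(Y,\sL|_Y),
\]
with $\xi$ acting on the first factor. Hence there is an exact sequence
\[
0\to\Gs(X,\sL)\xrightarrow{\ \xi\ }\Gs(X,\sL)\xrightarrow{\ \int_{T_1}\ }\Gs(Y,\sL')\to0.
\]
The last map is $S$-equivariant for the tempered $\bar S$-bundle $\sL':=(T_1\backslash\sL)\otimes\alpha$. This bundle is tame, because the stabilizer $S_y$ maps isomorphically onto the stabilizer of $y$ in $\bar S$.

Dually, $\xi$ is surjective on $D$, and $D^\xi=\Gs(Y,\sL')^*$. Therefore \eqref{hs} applies. Since $\xi$ is surjective on each $\CP_k\otimes D$, it follows from \eqref{poly} that $(\CP(S)\otimes D)^\xi$ has an exhaustive increasing filtration with graded pieces
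\[
\CP(\bar S)\otimes\Gs(Y,\sL'\otimes\alpha^k)^*,\qquad k\geq0.
\]
By the first induction, none of them has $\bar\s$-cohomology in positive degrees. So \eqref{hs} vanishes for $i>0$.
\end{proof}

Now let $W$ be any geometric representation of $S$. There is an exact sequence $0\to W\to W^0\to W'\to0$ with $W^0$ as in Proposition \ref{acyc} and $W'$ geometric. The dual sequence gives
\[
\oH^i(\s;\CP(S)\otimes W^*)\cong\oH^{i+1}(\s;\CP(S)\otimes W'^*),\qquad i>0.
\]
Cohomology vanishes in degrees above $\dim S$. Theorem \ref{solv} follows by descending induction on $i$.

\section{Resolutions of Casselman--Wallach representations}\label{secmain}

From now on $G$ is reductive, $P=MAN$ is a minimal parabolic subgroup, and $S:=AN$.

\subsection{Effacing cohomology classes}

\begin{prp}\label{efface}
Let $W$ be geometric, let $\pi$ be a Casselman--Wallach representation, and let $c\in\oH^i(G;(\pi\wot W)^*)$ with $i>0$. Then there is a surjection $\pi'\to\pi$ of Casselman--Wallach representations along which $c$ pulls back to zero.
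\end{prp}
\begin{proof}
After a first pullback, we may assume that $\pi=\pro_P^GE$ with $E$ finite dimensional. By \eqref{shapiro},
\[
\oH^i(G;(\pi\wot W)^*)=\oH^i(P;(E\otimes W)^*).
\]
Averaging over the compact group $M$ exhibits the right side as a direct summand of $\oH^i(\s;E^*\otimes W^*)$, naturally in $E$.

Regard $\CP(S)$ as a space of functions on $P/M$. It is then a union of finite dimensional representations of $P$, and it contains the constants. The representation $E\otimes W$ of $S$ is geometric. By Theorem \ref{solv}, the class $c$ maps to zero in $\oH^i(\s;\CP(S)\otimes E^*\otimes W^*)$. Hence it already maps to zero in $\oH^i(\s;\CP'\otimes E^*\otimes W^*)$, for some finite dimensional $P$-stable subspace $\CP'\subset\CP(S)$ containing the constants.

The inclusion of the constants is dual to a surjection $\CP'^*\otimes E\to E$. Take $\pi':=\pro_P^G(\CP'^*\otimes E)$.
\end{proof}

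\subsection{A resolution by inverse limits}\label{secres}
Let $\pi=V^\infty$, and let $J\subset\CZ$ be the annihilator of $V$. It has finite codimension. As $\oU(\g)$ is Noetherian, there is a resolution $R_\bullet\to V$ by projective $(\g,K)$-modules
\[
R_j=\oU(\g)\otimes_{\oU(\k)}\tau_j,
\]
where the $\tau_j$ are finite dimensional representations of $K$. For $k\ge1$, the quotient $R_j/J^kR_j$ is a Harish-Chandra module. Put
\[
\pi_{j,k}:=(R_j/J^kR_j)^\infty,\qquad\widehat\pi_j:=\varprojlim_k\pi_{j,k}.
\]
The transition maps are surjective, and $\widehat\pi_j$ is a nuclear representation in $\Smod_G$. Every continuous seminorm on it factors through some $\pi_{j,k}$. So for every $W$ in $\Smod_G$,
\begin{equation}\label{colim}
\oH^i(G;(\widehat\pi_j\wot W)^*)=\varinjlim_k\oH^i(G;(\pi_{j,k}\wot W)^*).
\end{equation}

\begin{lem}\label{exact}
The sequence $\cdots\to\widehat\pi_1\to\widehat\pi_0\to\pi\to0$ is exact.
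\end{lem}
\begin{proof}
The ideal $J$ is finitely generated and central in the Noetherian ring $\oU(\g)$. Hence the Artin--Rees lemma holds: for every $k$ there is $k'\ge k$ such that
\[
J^{k'}R_{j-1}\cap\partial R_j\subset J^k\partial R_j.
\]
Thus the map $\oH_j(R_\bullet/J^{k'}R_\bullet)\to\oH_j(R_\bullet/J^kR_\bullet)$ is zero for $j>0$. In degree zero these homologies equal $V$. Globalization and duality are exact, so the sequence
\[
0\to\pi^*\to\varinjlim_k\pi_{0,k}^*\to\varinjlim_k\pi_{1,k}^*\to\cdots
\]
is exact. It is the dual of the sequence in the lemma.
\end{proof}

For a $(\g,K)$-module $B$, let $B_J$ be the submodule of the vectors killed by a power of $J$. If $B$ is locally $\CZ$-finite, then $B_J$ is a direct summand, namely a sum of generalized eigenspaces. Since $R_j$ is finitely generated, Lemma \ref{zero} and \eqref{colim} give
\begin{equation}\label{hzero}
\oH^0(G;(\widehat\pi_j\wot W)^*)=\Hom_{\g,K}(R_j,\CA(W)_J).
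\end{equation}

\begin{prp}\label{vanish}
Let $W$ be geometric. Then for all $i>0$,
\[
\oH^i(G;(\widehat\pi_j\wot W)^*)=0\qquad\text{and}\qquad\oH^\CS_i(G;\widehat\pi_j\wot W)=0.
\]
Moreover, $\CQ_j:=(\widehat\pi_j\wot W)_G$ is Hausdorff.
\end{prp}
\begin{proof}
Let $c$ be a class of level $k$ in \eqref{colim}. By Proposition \ref{efface}, it is killed by a surjection $V'\to R_j/J^kR_j$ of Harish-Chandra modules. The summand $V'_J$ already surjects. Since $R_j$ is projective, the quotient map $R_j\to R_j/J^kR_j$ lifts to $V'_J$, and the lift factors through $R_j/J^{k'}R_j$ for some $k'\ge k$. So $c$ vanishes at level $k'$. This proves the first equality.

Augment the complex $C_\bullet(G;\widehat\pi_j\wot W)$ by the maximal Hausdorff quotient of its zeroth homology. The dual of the augmented complex is exact, by what we have just shown. Hence the augmented complex is exact, which gives the other assertions.
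\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{ext}}
Consider the total complex of the first quadrant double complex $C_p(G;\widehat\pi_q\wot W)$. By Lemma \ref{exact} and nuclearity, it maps quasi-isomorphically to $C_\bullet(G;\pi\wot W)$. By Proposition \ref{vanish}, it maps quasi-isomorphically to $\CQ_\bullet$. All three are complexes of Fr\'echet spaces, so Theorem \ref{main}(b) follows from Section \ref{secfre}.

The dual maps are also quasi-isomorphisms. By \eqref{hzero}, we get
\[
\oH^i(G;(\pi\wot W)^*)\cong\oH^i(\CQ_\bullet^*)=\Ext^i_{\g,K}(V,\CA(W)_J).
\]
On each of the other generalized eigenspaces of $\CA(W)$, some element of $J$ acts invertibly, while it kills $V$. These summands therefore contribute nothing to $\Ext$. The isomorphism is natural, because maps of Harish-Chandra modules lift to their projective resolutions uniquely up to homotopy, and $J$ may be replaced by any smaller ideal of finite codimension. This proves Theorem \ref{main}(a).

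For Theorem \ref{ext}, let $\lambda\in\CA(W')$. Apply the construction of Section \ref{secres} to the Harish-Chandra module $V$ generated by $\lambda$. By Proposition \ref{vanish}, we have $\oH^1(G;(\widehat\pi_0\wot W'')^*)=0$. By the long exact sequence and \eqref{hzero}, the map $R_0\to V\subset\CA(W')$ lifts to a map $R_0\to\CA(W)$. Hence $\lambda$ extends.

\section{Finiteness and Hausdorffness}\label{secfin}

\subsection{A proof of Theorem \ref{cw}}
Keep the notation of Section \ref{secres}. All the maps in the proof of Theorem \ref{main}(b) commute with $L$. So it suffices to study $\oH_i(\CQ_\bullet)$. Let $K_L$ be a maximal compact subgroup of $L$.

Let $\pi_1\to\pi_2\to\pi_3\to0$ be exact. Then $\Theta(\pi_2)\to\Theta(\pi_3)$ is surjective, and the image of $\Theta(\pi_1)$ is dense in its kernel. If $\Theta(\pi_1)$ is admissible, this image contains all $K_L$-finite vectors of the kernel. By induction on the length, $\Theta$ therefore takes Casselman--Wallach representations killed by a power of $J$ to Casselman--Wallach representations, and is right exact on them.

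The module $J^kR_j/J^{k+1}R_j$ is a quotient of a finite sum of copies of $R_j/JR_j$. Hence, for a fixed $j$, the composition factors of all the $\Theta(\pi_{j,k})$ lie in one finite set.

\emph{Hausdorffness.} The natural map $\CQ_j\to\varprojlim_k\Theta(\pi_{j,k})$ is a map of Fr\'echet spaces which is bijective on the duals, by \eqref{colim}. So it is an isomorphism. The complexes $\Theta(\pi_{\bullet,k})$ have surjective transition maps. Their homologies are Casselman--Wallach representations, so they have finite length and satisfy the Mittag-Leffler condition. By \cite[Chapter 0, Proposition 13.2.3]{Gr}, the continuous map
\begin{equation}\label{lim}
\oH_i(\CQ_\bullet)\to\varprojlim_k\oH_i(\Theta(\pi_{\bullet,k}))
\end{equation}
is bijective. Hence $\oH_i(\CQ_\bullet)$ is Hausdorff, and it is a representation in $\Smod_L$.

\emph{Admissibility.} Let $\kappa$ be an irreducible representation of $K_L$, and put
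\[
B_{j,k}:=\Hom_{K_L}(\kappa,\Theta(\pi_{j,k})).
\]
This is a finite dimensional $\CZ/J^k$-module, and $B_{j,k+1}/J^kB_{j,k+1}=B_{j,k}$ by right exactness. So
\[
\Hom_{K_L}(\kappa,\CQ_j)=\varprojlim_kB_{j,k}
\]
is finitely generated over the $J$-adic completion of $\CZ$, which is Noetherian. The same then holds for $\Hom_{K_L}(\kappa,\oH_i(\CQ_\bullet))$.

Every element of $J$ acts null-homotopically on $R_\bullet$. The homotopy descends to all the quotients $R_\bullet/J^kR_\bullet$, and hence passes to $\CQ_\bullet$. So $J$ kills the homology, and $\Hom_{K_L}(\kappa,\oH_i(\CQ_\bullet))$ is finite dimensional.

\emph{Finite length.} By admissibility, each $K_L$-isotypic subspace of $\oH_i(\CQ_\bullet)$ injects into a single term of the limit \eqref{lim}. Therefore the irreducible subquotients of its $K_L$-finite vectors lie in a finite set. An admissible module with this property has finite length. This proves Theorem \ref{cw}.

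\subsection{A proof of Theorem \ref{sph}}
Put $W:=\pro_H^GF$, with $L$ acting by right translations and on $F$. This is a representation in $\Smod_{G\times L}$, and it is geometric for $G$. By \eqref{shapiro},
\[
\oH^\CS_i(G;\pi\wot W)=\oH_i^\CS(H;\pi\otimes F)
\]
as representations of $L$. By Theorem \ref{cw}, it suffices to show that the maximal Hausdorff quotient $\Theta(\pi)$ of $(\pi\otimes F)_H$ is a Casselman--Wallach representation, for every $\pi$.

We use the following theorem of Kobayashi and Oshima \cite[Theorem A]{KO}. If $H'$ is a real spherical subgroup of $G$ and $F'$ is a finite dimensional representation of $H'$, then the space of $H'$-invariant continuous functionals on $\pi\otimes F'$ is finite dimensional.

Write $L=K_LA_LN_L$. By assumption,
\[
\mathfrak h+\mathfrak n_L+\mathfrak p'=\g
\]
for some minimal parabolic subgroup $P'$ of $G$. As $a$ tends to infinity in the positive chamber of $A_L$, the subspace $\Ad(a)\k_L$ tends to a subspace containing $\mathfrak n_L$. So $\mathfrak h+\Ad(a)\k_L+\mathfrak p'=\g$ for some $a$. Since $a$ normalizes $H$, the group $HK_L$ is real spherical. Thus $\Theta(\pi)$ is admissible.

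Its $K_L$-finite vectors form a direct sum of Harish-Chandra modules, with distinct generalized characters of $\oU(\mathfrak l)^L$. Dividing by the closure of all summands but one, we get a Casselman--Wallach quotient of $\Theta(\pi)$. If this quotient is nonzero, it has a nonzero $N_L$-invariant continuous functional, by the embedding theorem. Functionals coming from different summands are linearly independent. Since $HN_L$ is real spherical, only finitely many summands are nonzero. This proves Theorem \ref{sph}.

\begin{remark}
The complex $\CQ_\bullet$ also gives a short second proof of the comparison theorem of Xiao and Yu \cite{XY}. Let $H\rtimes L$ be a parabolic subgroup with unipotent radical $H$, and let $F=\BC$. Frobenius reciprocity gives $\Theta(V^\infty)=(V/\mathfrak hV)^\infty$. Each $R_j$ is free over $\oU(\mathfrak h)$, and $\bar R_j:=R_j/\mathfrak hR_j$ is finitely generated over $\oU(\mathfrak l)$. The algebra $\CZ$ acts on $\bar R_j$ through the center of $\oU(\mathfrak l)$. By the Artin--Rees lemma, the inverse system $\oH_i(\bar R_\bullet/J^k\bar R_\bullet)$ is pro-isomorphic to the constant system $\oH_i(\mathfrak h;V)$. So \eqref{lim} becomes
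\[
\oH_i^\CS(H;V^\infty)\cong\oH_i(\mathfrak h;V)^\infty.
\]
\end{remark}

\subsection{A proof of Proposition \ref{counter}}
Consider the following operator on $\CS(\BR^2)^{\oplus2}$, where $x,z$ are the coordinates of $\BR^2$:
\[
\mathsf D:=\begin{pmatrix}\partial_x+x-z&0\\ z&x\end{pmatrix}.
\]
The Schwartz functions killed by $\partial_x+x-z$ are the functions $g(z)e^{-(x-z)^2/2}$ with $g\in\CS(\BR)$. Therefore $(0,h)$ lies in the image of $\mathsf D$ if and only if
\[
h(0,\cdot)\in ze^{-z^2/2}\CS(\BR).
\]
This subspace contains $zC_c^\infty(\BR)$ but not $ze^{-z^2/2}$, so it is not closed. Hence the image of $\mathsf D$ is not closed. Write
\[
\mathsf D=D_1\partial_x+D_2\,ix+D_3\,iz
\]
with constant complex matrices $D_l$, and note that $D_2=-i$ is invertible.

Realize $\omega$ on $\CS(\BR^9)$, with coordinates $x,z,a_1,a_2,a_3,b_1,\dots,b_4$. Let $\mathbf A$ and $\mathbf B$ be the real spans of the $a$'s and of the $b$'s. Identify $\mathbf B$ with $\BC^2$ as a real vector space. Define a real linear surjection $\mu:\Sym^2(\mathbf A\oplus\mathbf B)\to\mathbf B$ by
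\[
\mu(a_lb)=D_lb\quad(b\in\mathbf B),\qquad\mu(\Sym^2\mathbf A)=\mu(\Sym^2\mathbf B)=0.
\]
The operators
\[
\Xi:=a_1\partial_x+ia_2x+ia_3z\qquad\text{and}\qquad iq\quad(q\in\ker\mu)
\]
come from commuting nilpotent elements of $\mathfrak{sp}_{18}(\BR)$. Let $U$ be the abelian unipotent Nash subgroup that these elements generate. Then $\oH_0^\CS(U;\omega)=\omega/\mathfrak u\omega$.

The ideal generated by $\ker\mu$ contains all cubic monomials in the $a$'s and $b$'s. So Taylor's formula identifies the quotient of $\omega$ by the images of the operators $iq$ with
\[
\CS(\BR^2)\otimes\big(\BC\oplus(\mathbf A\oplus\mathbf B)_\BC\oplus\mathbf B_\BC\big).
\]
The three summands have degrees $0$, $1$ and $2$, and $\Xi$ raises the degree by one. In degree one, it kills the $\mathbf A$-part. On the $\mathbf B$-part it is $D_1\partial_x+D_2\,ix+D_3\,iz$, where each $D_l$ is viewed as a real endomorphism of $\mathbf B$ and then complexified.

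Now $\mathbf B_\BC$ is the direct sum of $\BC^2$ and its conjugate. Both summands are stable under the $D_l$, and on the first one the operator is $\mathsf D$. Thus the cokernel of $\mathsf D$ is a topological direct summand of $\oH_0^\CS(U;\omega)$, which is therefore not Hausdorff.

\begin{thebibliography}{CWYZ}
\bibitem[AGKL]{AGKL} A. Aizenbud, D. Gourevitch, B. Kr\"otz and G. Liu, \emph{Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture}, Math. Z. 283 (2016), with erratum; arXiv:1403.5917.
\bibitem[AS]{AS} A. Aizenbud and E. Sayag, \emph{Homological multiplicities in representation theory of $p$-adic groups}, Math. Z. 294 (2020).
\bibitem[BK]{BK} J. Bernstein and B. Kr\"otz, \emph{Smooth Fr\'echet globalizations of Harish-Chandra modules}, Israel J. Math. 199 (2014).
\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
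\bibitem[CHM]{CHM} W. Casselman, H. Hecht and D. Mili\v{c}i\'c, \emph{Bruhat filtrations and Whittaker vectors for real groups}, Proc. Sympos. Pure Math. 68 (2000).
\bibitem[CWYZ]{CWYZ} K. Y. Chan, K. Wu, J. Yu and H. Zhang, \emph{Stability of the smooth Casselman--Jacquet functor}, arXiv:2606.06243.
\bibitem[CS]{CS} Y. Chen and B. Sun, \emph{Schwartz homologies of representations of almost linear Nash groups}, J. Funct. Anal. 280 (2021). Numbering follows the corrected arXiv version.
\bibitem[Fr]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem[GX]{GX} Z. Geng and H. Xue, \emph{Casselman--Wallach property for homological theta lifting}, arXiv:2601.14832.
\bibitem[GSS]{GSS} D. Gourevitch, S. Sahi and E. Sayag, \emph{Invariant functionals on Speh representations}, Transform. Groups 20 (2015).
\bibitem[Gr]{Gr} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).
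\bibitem[HS]{HS} J. Hong and B. Sun, \emph{Generalized semi-invariant distributions on $p$-adic spaces}, Math. Ann. 367 (2017).
\bibitem[Ho]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[KO]{KO} T. Kobayashi and T. Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. 248 (2013).
\bibitem[Li]{Li} W.-W. Li, \emph{Higher localization and higher branching laws}, arXiv:2207.08994.
\bibitem[ST]{ST} M. Suzuki and H. Tamori, \emph{Epsilon dichotomy for linear models: the Archimedean case}, arXiv:2207.00743.
\bibitem[Tr]{Tr} F. Tr\`eves, \emph{Topological Vector Spaces, Distributions and Kernels}, Academic Press, 1967.
\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
\bibitem[Wa]{Wa} N. Wallach, \emph{Real Reductive Groups I, II}, Academic Press, 1988 and 1992.
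\bibitem[WZ]{WZ} K. Wu and H. Zhang, \emph{Archimedean Bernstein--Zelevinsky theory and homological branching laws}, arXiv:2509.08719.
\bibitem[XY]{XY} J. Xiao and J. Yu, \emph{A proof of Casselman's comparison conjecture}, arXiv:2611.25367.
\end{thebibliography}
\end{document}
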